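\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathrm{e}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\osc}{\operatorname{osc}}

\title{Uniqueness Implies Comparison and Rapid Mixing\\ for Gibbs Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dobrushin's comparison theorem and its block versions bound the distance
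between two high-dimensional distributions by the distance between their
local specifications. They require a contraction condition, of which
uniqueness of the Gibbs measure is a consequence. We show that uniqueness
itself suffices. Consider a spin system with any finite number of spins and
positive weights, whose interaction matrix satisfies an explicit generic
condition. If the Gibbs measure is unique on all graphs of maximum degree
$\Delta$ under all boundary conditions, then on every such finite graph a
comparison theorem holds with a polynomial constant, and Glauber dynamics
mixes in polynomial time. No rate of decay is assumed, so critical points are
included. Strong spatial mixing on this class of graphs, with an arbitrarily
small exponential rate, is equivalent to a dimension-free comparison theorem,
and yields $O(n\log n)$ mixing and deterministic approximate counting. Such
implications were known for two spins and for graphs of subexponential growth.
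The proofs show that a graph which violates the conclusion can be made into an
amplifier of boundary conditions. The results extend to proper colorings at
the cost of one unit of degree.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

A Gibbs measure is described by its local specification, that is, by the law
of the spin at each site given all other spins. One can ask this description
to determine the measure in two senses. The qualitative question is whether an
infinite system has only one measure with the given specification. The
quantitative question is whether a measure $\tilde\rho$ whose specification is
close to that of $\rho$ must itself be close to $\rho$, with an error that
remains under control as the number of sites grows. An estimate of the second
kind is called a comparison theorem. Such estimates are what is needed in the
analysis of algorithms. For example, when $\tilde\rho$ is $\rho$ conditioned
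on an event, a comparison theorem says that this event is not a bottleneck for
Glauber dynamics.

Dobrushin \cite{Dob70} answered both questions when the influences between
sites sum to less than one; see also \cite{Fol82}. Dobrushin and Shlosman
\cite{DS85} and Weitz \cite{Wei05} replaced sites by blocks in the uniqueness
criterion. Rebeschini and van Handel \cite{RvH14} proved the corresponding
comparison theorems, in order to reach as much as possible of the region where
uniqueness holds. In all these results, uniqueness and comparison are two
consequences of a contraction condition that must be verified separately. This
leaves open whether any such condition is needed. \emph{Is a comparison
theorem valid wherever the Gibbs measure is unique?} With rapid mixing in
place of comparison, this is also a basic question of approximate counting.

Two settings are well understood. On lattices and other graphs of slow growth,
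strong spatial mixing with an exponential rate implies rapid mixing
\cite{SZ92,MO94,DSVW04,GMP05}, because exponential decay beats the size of a
sphere. For systems with two spins, Weitz's self-avoiding walk tree
\cite{Wei06} reduces general graphs to trees. This has led to efficient
algorithms up to the uniqueness threshold \cite{LLY13,MS13,ALO20,CLV21}, and
recently to polynomial mixing at the threshold itself \cite{CCYZ25,CJMYZ26}.

With three or more spins on general graphs, neither mechanism is available.
Sly \cite{Sly08} showed that regular trees are no longer the worst case for
uniqueness. The general criteria for rapid mixing and counting, such as
spectral and coupling independence \cite{ALO20,CLV21,CFGZZ}, are usually
verified by bounding the \emph{sum} of the influences of one site on all
others. Spatial mixing bounds only the \emph{joint} influence of a set of
distant sites, and a sphere of radius $R$ may contain $(\Delta-1)^R$ sites.
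Weitz \cite{Wei04} conjectured that strong spatial mixing and rapid mixing
nevertheless go together. As is pointed out in \cite{CLMM23}, no general
implication was known beyond graphs of slow growth. The results that approach
uniqueness thresholds for many spins concern particular models on particular
graphs, such as colorings of graphs of large girth \cite{CLMM23} and the Potts
model on random regular graphs and lattices \cite{BGPZ26}.

In this paper we answer the question for generic spin systems with positive
weights on the class of all graphs of a given maximum degree. Theorem
\ref{thm:main} states that uniqueness on this class, under all boundary
conditions, implies a comparison theorem with a polynomial constant. Theorem
\ref{thm:free} states that strong spatial mixing on this class is equivalent
to a dimension-free comparison theorem with the same rate of decay, however
small that rate is compared with the growth of the graphs. In both theorems it
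suffices to assume the hypothesis on graphs whose cycles have bounded length.
These graphs, which are trees of finite pieces, thus play for many spins the
role that trees play for two.

The proofs have two parts. First, we observe the spins through an erasure
channel, designed so that the conditional distribution is again an instance of
the same model. In this instance each erased edge is replaced by a small graph
to which outside input can be attached. A comparison theorem follows from a
bound on the sum of the influences of the erased edges alone. Second, if this
sum is too large for a single finite graph, that graph amplifies a small
change of its inputs. A tree of such amplifiers carries a boundary condition
from infinity to its root, which contradicts the hypothesis. The first part is
a localization scheme in the sense of Chen and Eldan \cite{CE22}, and its
passage from pairs of edges to the whole system is in the spirit of the
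local-to-global arguments of \cite{Opp18,AL20,ALO20}. The second part has some
kinship with the gadgets used in hardness proofs \cite{Sly10}. Other borrowed
steps are credited where they occur.

Our hypotheses concern a whole class of graphs, and we make no claim when they
hold only for one graph or one sequence of graphs. We also do not locate the
uniqueness region of any particular model. What we show is that nothing beyond
locating it is required.

Section \ref{sec:results} fixes the setting and states the two theorems, which
are proved in section \ref{sec:proofs}. Section \ref{sec:appl} derives the
consequences for sampling and counting, and treats proper colorings.

\section{Main results}
\label{sec:results}

\subsection{Setting and notation}

\subsubsection*{Models and instances}

Fix integers $q\ge2$ and $\Delta\ge3$, and let $[q]=\{1,\ldots,q\}$. A
\emph{model} consists of a nonempty set $\mathcal A$ of symmetric $q\times q$
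matrices and a nonempty set $\Lambda$ of vectors in $\mathbb R^q$, all of
whose entries lie in $[\kappa,\kappa^{-1}]$ for some $\kappa>0$. It is
\emph{homogeneous} if both sets are singletons.

An \emph{instance} is a finite or countable simple graph $G=(V,E)$ of maximum
degree at most $\Delta$, with a matrix $A_e\in\mathcal A$ on each edge, a
vector $\lambda_i\in\Lambda$ at each vertex, and a \emph{pinning}, that is, an
assignment of spins to a possibly empty set of vertices. The other vertices
are \emph{free}, and form the set $I$. Let $\bbS\subseteq[q]^V$ be the set of
configurations that extend the pinning. The Gibbs measure of a finite instance
is
$$
 \rho(x)=\frac1Z\prod_{i\in V}\lambda_i(x_i)\prod_{e\in E}A_e(x_e),
 \qquad x\in\bbS,
$$
where $x_e\in[q]^2$ is the pair of spins on $e$, listed in some fixed order. A
Gibbs measure of an infinite instance is a probability measure on $\bbS$ whose
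conditional law on each finite subset of $I$, given the remaining spins, is
given by this formula.

We write $\rho_i,\rho_e$ for marginals, $\rho^{i\to a}$ for $\rho$ conditioned
on $x_i=a$, and $d$ for graph distance. The norm $\|\cdot\|$ of a vector,
matrix or signed measure is the sum of the absolute values of its entries.
Products and quotients of vectors are taken entrywise.

\begin{defn}
A matrix $A$ with rows $A_1,\ldots,A_q$ is \emph{nondegenerate} if it is
invertible and $A_aA_b\ne A_cA_d$ for any four distinct spins $a,b,c,d$. A
model is nondegenerate if $\mathcal A$ contains at least one nondegenerate
matrix.
\end{defn}

The degenerate matrices lie in a proper algebraic subset. For $q\le3$
nondegeneracy is just invertibility. The ferromagnetic and antiferromagnetic
Potts models are nondegenerate for every $q$ and every nonzero finite coupling.

\subsubsection*{Classes of graphs}

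A class $\cG$ of finite graphs of maximum degree at most $\Delta$ is
\emph{admissible} if it contains the graph with one vertex and is closed under
taking subgraphs, taking disjoint unions, subdividing edges, and adding an
edge between different components when the degree bound permits. The main
example is the class of all graphs of maximum degree at most $\Delta$. The
planar graphs among them, and those of girth at least $g$, also form
admissible classes. Let $\cG_L$ consist of the graphs in $\cG$ with no cycle
longer than $L$. An infinite graph is said to belong to a class if all its
finite subgraphs do.

\begin{defn}
\emph{Strong spatial mixing with rate $\beta$} holds on a class of graphs if
there is a constant $C$ such that $\|\rho_i-\rho_i'\|\le C\ee^{-\beta\ell}$
whenever $\rho,\rho'$ are the Gibbs measures of two finite instances on a
graph in the class that differ only in the values of pinned spins at distance
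at least $\ell$ from $i$.
\end{defn}

\subsubsection*{Local errors}

Let $\rho$ be the Gibbs measure of a finite instance, and let $\tilde\rho$ be
any probability measure on $\bbS$. For $j\in I$, let $\gamma^j_x$ and
$\tilde\gamma^j_x$ be the laws of the spin at $j$ given the other coordinates
of $x$ under $\rho$ and $\tilde\rho$. As in \cite{Fol82,RvH14}, the local
error at $j$ is measured on average:
$$
 b_j:=\int\tilde\rho(dx)\,\|\gamma^j_x-\tilde\gamma^j_x\|.
$$
For $F:\bbS\to\mathbb R$ and $i\in I$, let $\delta_iF$ be the largest change
in $F$ caused by changing the spin at $i$.

\subsection{Main result}

\begin{theorem}
\label{thm:main}
Fix a nondegenerate model and an admissible class $\cG$. Suppose that for every
$L$, every infinite instance on a graph in $\cG_L$ has a unique Gibbs measure.
Then there is a constant $C$ such that
\begin{equation}
\label{eq:main}
 \|\rho-\tilde\rho\|\le n^C\sum_{j\in I}b_j
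\end{equation}
for every instance on a graph in $\cG$ with $2\le n<\infty$ vertices and every
probability measure $\tilde\rho$ on $\bbS$.
\end{theorem}

The hypothesis holds in particular if the Gibbs measure is unique on all
infinite graphs in $\cG$ under all pinnings. It involves no rate of decay and
no margin in the parameters. Since $b_j$ is an average under $\tilde\rho$, the
inequality \eqref{eq:main} bounds the conductance of Glauber dynamics, which
therefore mixes in polynomial time (Corollary \ref{cor:poly}).

\subsection{A dimension-free comparison theorem}

Theorem \ref{thm:main} applies at critical points, such as the Ising model
with $\tanh J=1/(\Delta-1)$; see \cite{Wei06,MS13} for uniqueness in this
case. At such a point one cannot expect dimension-free bounds of the classical
kind. Indeed, on a regular tree the root then has the same total influence on
every sphere. The next theorem determines when such bounds hold.

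\begin{theorem}
\label{thm:free}
Fix a nondegenerate model, an admissible class $\cG$, and $\alpha>0$. The
following are equivalent.
\begin{enumerate}
\item For every $0<\beta<\alpha$ and every $L$, strong spatial mixing with
rate $\beta$ holds on $\cG_L$, with a constant that may depend on $L$.
\item For every $0<\beta<\alpha$, strong spatial mixing with rate $\beta$
holds on $\cG$.
\item For every $0<\beta<\alpha$ there is a constant $C$ such that
\begin{equation}
\label{eq:free}
 |\rho F-\tilde\rho F|\le
 C\sum_{j\in I}b_j\,\max_{i\in I}\big\{\delta_iF\,\ee^{-\beta d(i,j)}\big\}
\end{equation}
for every finite instance on a graph in $\cG$, every probability measure
$\tilde\rho$ on $\bbS$, and every function $F$.
\end{enumerate}
\end{theorem}

Replacing the maximum in \eqref{eq:free} by a sum gives the classical form
$\sum_{i,j}\delta_iF\,D_{ij}b_j$ with $D_{ij}=C\ee^{-\beta d(i,j)}$. The
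maximum is important, because this matrix need not have bounded row or column
sums. It shows, for instance, that $\rho$ and $\tilde\rho$ can be coupled with
at most $C\sum_jb_j$ disagreements on average. Thus \eqref{eq:free} is
nonlinear in $(\delta_iF)_{i\in I}$, like the bounds that are sketched in
\cite{RvH14} under conditions of Dobrushin--Shlosman type.

\begin{remark}
Let $\tilde\rho=\rho^{i\to a}$. Then $b_j=0$ for $j\ne i$, and \eqref{eq:free}
shows that the sum of the influences of $i$ on all sites at distance $R$ is
$O(\ee^{-\beta R})$. Applying spatial mixing to each site separately would
lose a factor of order $(\Delta-1)^R$. On an admissible class this factor is
absent.
\end{remark}

\begin{remark}
A degenerate model becomes nondegenerate if one adds a generic matrix to
$\mathcal A$, which may be arbitrarily close to a matrix already present. The
theorems then apply, but their hypotheses must hold for the enlarged model.
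\end{remark}

\section{Proofs}
\label{sec:proofs}

Throughout this section we fix a nondegenerate $A\in\mathcal A$ and some
$\lambda\in\Lambda$. Positive constants $c,C$ may change from line to line.
They depend on the model, on $\Delta$, and on the fixed parameters in the
statement being proved, but never on the instance or on $\tilde\rho$.

\subsection{Probes}

Suppose that a vertex is joined, by an edge with matrix $A$, to the root of an
otherwise disjoint instance whose root marginal is $m$. Summing out that
instance multiplies the weight vector of the vertex by a constant times $Am$.
We then say that the vertex \emph{receives the message} $m$.

A \emph{probe} is a path that can be substituted for an edge. It is described
by a word $\theta=\sigma_1\cdots\sigma_\ell$ in the letters
$0,1,\ldots,q,\circ,\star$, with one letter for each interior vertex. The
interior vertices are free. The letter $0$ means that the vertex has no third
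neighbor, $a\in[q]$ means that it has a leaf pinned to $a$, and $\circ$ means
that it has a free leaf. A vertex with the letter $\star$ is a \emph{port},
which receives a message $m$. All new edges carry $A$ and all new vertices
carry $\lambda$. Writing $D(h)$ for the diagonal matrix with diagonal $h$, set
$$
 h_0=\one,\quad h_a=A_a,\quad h_\circ=A\lambda,\quad h_\star=Am,
 \qquad g_\sigma=D(\lambda h_\sigma)A,\quad
 g_\theta=g_{\sigma_1}\cdots g_{\sigma_\ell}.
$$
The interaction that the probe induces between its endpoints is
$B^\theta=Ag_\theta$.

By a \emph{pair} $(m,v)$ we mean a probability vector $m$ on $[q]$ and a vector
$v$ with $\sum_av(a)=0$ and $\|v\|=1$. For a port $k$, let $\partial_k$ denote
the derivative at $s=0$ when the message at that port alone is changed to
$m+sv$. Below, logarithms of matrices are entrywise, and
$\langle\xi,B\rangle=\sum_{a,b}\xi(a,b)B(a,b)$.

\begin{lem}
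\label{lem:probe}
There is a constant $C_0$ such that for every pair $(m,v)$ there is a set
$\Theta$ of $q^2$ nonempty words of length at most $C_0$ with the following
properties.
\begin{enumerate}
\item[(a)] $\|\xi\|\le C_0\max_{\theta\in\Theta}|\langle\xi,B^\theta\rangle|$
for every $q\times q$ matrix $\xi$.
\item[(b)] $\|\xi\|\le C_0\sum_k|\langle\xi,\partial_k\log B^\theta\rangle|$
for every $\theta\in\Theta$ and every $q\times q$ matrix $\xi$ whose entries
sum to zero. The sum is over the ports of $\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
The matrix $N=D(Av/Am)$ is not scalar, as $A$ is invertible and $v$ is not
proportional to $m$. Let $\cW(\theta)$ be the linear span of $\Id$ and of the
matrices
$$
 (\partial_kg_\theta)g_\theta^{-1}
 =g_{\sigma_1\cdots\sigma_{k-1}}\,N\,g_{\sigma_1\cdots\sigma_{k-1}}^{-1},
 \qquad \sigma_k=\star.
$$
Concatenation of words gives
$\cW(\theta\theta')=\cW(\theta)+g_\theta\cW(\theta')g_\theta^{-1}$. Choose
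$\theta$ such that $\cW=\cW(\theta)$ has maximal dimension. We claim that
$\cW$ contains all matrices.

By maximality, $\cW(\theta\theta'\theta)=\cW$ for every word $\theta'$. Thus
conjugation by $g_\theta g_{\theta'}$ maps $\cW$ into, and hence onto, itself.
As $\theta'$ may be empty, $\cW$ is invariant under conjugation by the group
generated by the $g_\sigma$. This group contains $D(h_\sigma)=g_\sigma
g_0^{-1}$. Since $\cW(\theta\star)=\cW$, we also have $N\in\cW$.

Conjugation by $D(h)$ multiplies the matrix unit $\mathsf E_{ab}$ by
$h(a)/h(b)$. Let $a\ne b$ and $(c,d)\ne(a,b)$. We check that
$h(a)h(d)\ne h(b)h(c)$ for some $h\in\{A_1,\ldots,A_q,A\lambda\}$. Otherwise
$A_aA_d=A_bA_c$, as $A$ is symmetric. The sets $\{a,d\}$ and $\{b,c\}$ are
then disjoint, since cancelling a common factor would give two equal rows. By
nondegeneracy the four spins are not distinct, so up to symmetry $a=d$ and
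$A_a^2=A_bA_c$. Now $h(a)^2=h(b)h(c)$ for $h=A\lambda$ is a case of equality
in the Cauchy--Schwarz inequality. Hence $A_b$ and $A_c$ are proportional, so
$b=c$ and $A_a=A_b$, which is impossible.

Each off-diagonal unit therefore spans a joint eigenspace of these commuting
conjugations. Consequently, $\mathsf E_{ab}\in\cW$ as soon as some element of
$\cW$ has a nonzero entry in the off-diagonal position $(a,b)$.

The matrix $g=g_0$ has no zero entries. It follows that each row of $g^{-1}$
has at least two nonzero entries, and that a diagonal matrix $N'$ for which
$gN'g^{-1}$ is diagonal must be scalar. In particular $gNg^{-1}$ is not
diagonal, so $\mathsf E_{ab}\in\cW$ for some $a\ne b$. The $(i,j)$ entry of
$g\mathsf E_{ab}g^{-1}$ is $g_{ia}(g^{-1})_{bj}$. Thus for some $j$ we have
$\mathsf E_{ij}\in\cW$ for all $i\ne j$. The $(k,l)$ entry of
$g^{-1}\mathsf E_{ij}g$ is $(g^{-1})_{ki}g_{jl}$, and for each $k$ this is
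nonzero for some $i\ne j$. So $\cW$ contains all off-diagonal units. The
annihilator of $\cW$ under the trace pairing therefore consists of diagonal
matrices. It is invariant under conjugation by $g$, so it consists of scalars,
and it is zero because $\Id\in\cW$. This proves the claim.

Let $\Theta=\{a\theta b:a,b\in[q]\}$. For each $\theta'\in\Theta$ the space
$\cW(\theta')$ contains all matrices, so $B^{\theta'}$ and its derivatives
$\partial_kB^{\theta'}$ span all matrices. Dividing entrywise by $B^{\theta'}$
gives (b) with some constant. Next,
$$
 B^{a\theta b}=A\,D(\lambda A_a)\,B^\theta\,D(\lambda A_b)\,A.
$$
The vectors $\lambda A_a$ form a basis and $B^\theta$ has positive entries, so
the span of these matrices contains every $A\mathsf E_{cd}A$. This gives (a)
with some constant. Both properties persist, with the same words and a locally
bounded constant, in a neighborhood of $(m,v)$. As the set of pairs is compact,
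the proof is complete.
\end{proof}

We fix such a set $\Theta$ for each pair. The entries of $B^\theta$,
$\theta\in\Theta$, are bounded above and away from zero, uniformly in the pair.

\subsection{A general comparison principle}

Fix a finite instance with $n\ge2$ vertices and $M$ edges, and a pair $(m,v)$.
Let $X\sim\rho$. Given $X$, define independent observations
$Y_e\in\Theta\sqcup[q]^2$, $e\in E$, by
$$
 \PP[Y_e=\theta\,|\,X]=\eta\,\frac{B^\theta(X_e)}{A_e(X_e)}
 \quad(\theta\in\Theta),\qquad Y_e=X_e\ \text{ otherwise}.
$$
The edge $e$ is \emph{erased} if $Y_e\in\Theta$, and \emph{revealed}
otherwise. The constant $\eta>0$ is chosen so that the probability of erasure
given $X$ is at most a small constant $p\le\frac12$, to be fixed in Lemma
\ref{lem:end}.

For $S\subseteq E$, Bayes' formula shows that the law of $X$ given $Y_S$ is
obtained as follows: pin the endpoints of the revealed edges in $S$, and
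replace each erased edge $e\in S$ by the probe $Y_e$. In particular, this law
does not depend on $\eta$.

For distinct $e,e'\notin S$, let $r(e,e'|Y_S)$ be the least $r\in[0,1]$ such
that the law of $(X_e,X_{e'})$ given $Y_S$ dominates $1-r$ times the product
of its marginals. It vanishes for edges in different components. Let $d(e,e')$
be the distance between $e$ and $e'$ as sets of vertices. We define the
\emph{gain}
\begin{equation}
\label{eq:gain}
 \Gamma(R):=\max_{e,S,Y_S}\
 \sum_{\substack{e'\in S\text{ erased}\\ d(e,e')\ge R}}
 r(e,e'|Y_{S\setminus e'}),
\end{equation}
where the maximum is over $e\in E$, $S\subseteq E\setminus e$, and values of
$Y_S$ of positive probability. It is essential that the sum is over erased
edges only, since these are the places where input can be attached.

Call $w:V\to(0,\infty)$ \emph{$\beta$-regular} if $w_i\le\ee^\beta w_j$ for all
neighbors $i,j$, and set $w_e=\max_{i\in e}w_i$.

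\begin{prop}
\label{prop:comp}
Let $K<\infty$ and $\alpha\ge0$. Suppose that for some pair $(m,v)$ we have
$\Gamma(R)\le K\ee^{-\alpha R}$ for all integers $R\ge1$. Then \eqref{eq:main}
holds. If $0\le\beta<\alpha$, then for every $\beta$-regular $w$ we also have
\begin{equation}
\label{eq:marg}
 \sum_{i\in I}w_i\,\|\rho_i-\tilde\rho_i\|\le C\sum_{j\in I}w_jb_j.
\end{equation}
\end{prop}

For the proof, let $f=(d\tilde\rho/d\rho)(X)$, so that
$b_j=\EE|f-\EE[f|X_{V\setminus j}]|$. Define
$$
 f_S=\EE[f|Y_S],\qquad \nabla_ef_S=f_{S\cup e}-f_{S\setminus e}.
$$
We will compare the size of $\nabla_ef_S$ for $S=\varnothing$ and $S=E$ by
adding edges to $S$ at random. The first lemma controls the effect of one
additional edge.

\begin{lem}
\label{lem:two}
Let $e,e'\notin S$ be distinct, let $\EE_S$ denote expectation given $Y_S$,
and let $r=r(e,e'|Y_S)$. Then
\begin{align}
 \EE_S|\nabla_ef_S|&\le\EE_S|\nabla_ef_{S\cup e'}|+r\,\EE_S|\nabla_{e'}f_S|,
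 \label{eq:two1}\\
 \EE_S|\nabla_{e'}f_S|&\le C\,\EE_S\big[
 \one_{e'\text{ \rm erased}}|\nabla_ef_{S\cup e'}|
 +\one_{e\text{ \rm erased}}|\nabla_{e'}f_{S\cup e}|\big].
 \label{eq:two2}
\end{align}
\end{lem}

\begin{proof}
We work conditionally on $Y_S$. By the tower property,
$$
 \nabla_ef_S=\EE_S[\nabla_ef_{S\cup e'}|Y_e]+\EE_S[\nabla_{e'}f_S|Y_e].
$$
The law of $(Y_e,Y_{e'})$ is $1-r$ times the product of its marginals plus $r$
times another coupling of them. As $\nabla_{e'}f_S$ is a centered function of
$Y_{e'}$, the last term has $L^1$ norm at most $r\,\EE_S|\nabla_{e'}f_S|$. This
proves \eqref{eq:two1}.

Let $\omega$ be the expectation on the right of \eqref{eq:two2}, and let
$\varphi(y,y')=\EE_S[f|Y_e=y,Y_{e'}=y']$. Each value in $\Theta^2$ has
probability at least $c$. Hence changing one argument of $\varphi$ within
$\Theta^2$ changes it by at most $C\omega$. Subtracting a constant from $f$
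does not affect \eqref{eq:two2}, so we may assume that $|\varphi|\le C\omega$
on $\Theta^2$. For $x,x'\in[q]^2$ put
$$
 \xi(x,x')=\frac{\EE_S[f\,\one_{X_e=x,\,X_{e'}=x'}]}{A_e(x)A_{e'}(x')}.
$$
Then for $\theta,\theta'\in\Theta$,
$$
 \eta^2\,\Big|\sum_{x,x'}\xi(x,x')B^\theta(x)B^{\theta'}(x')\Big|
 =\big|\EE_S[f\,\one_{Y_e=\theta,\,Y_{e'}=\theta'}]\big|\le C\omega.
$$
Applying Lemma \ref{lem:probe}(a) in each variable gives $\|\xi\|\le C\omega$.
Thus $\hat f=\EE_S[f|X_e,X_{e'}]$ satisfies $\EE_S|\hat f|\le C\omega$. Since
$\nabla_{e'}f_S=\EE_S[\hat f|Y_{e'}]-\EE_S\hat f$, we obtain \eqref{eq:two2}.
\end{proof}

When all edges have been observed, the unknown spins form small independent
clusters. The next lemma is a variant of the shattering argument of
\cite{CLV21}.

\begin{lem}
\label{lem:end}
Let $\beta\ge0$. If $p$ is sufficiently small, depending only on the model,
$\Delta$ and $\beta$, then for every $\beta$-regular $w$
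$$
 \sum_{e\in E}w_e\,\EE|\nabla_ef_E|\le C\sum_{j\in I}w_jb_j,
 \qquad\quad
 \EE|f-f_E|\le C\sum_{j\in I}b_j.
$$
\end{lem}

\begin{proof}
For $j\in I$, let $\osc_jf$ be the oscillation of $f$ when $X_j$ varies and
the other spins are fixed. As $\gamma^j_x\ge c$, we have
$\EE\osc_jf\le Cb_j$.

Let $K_e$ be the set of vertices connected to an endpoint of $e$ by erased
edges, including these endpoints. It is determined by $Y_{E\setminus e}$, and
all edges that leave it are revealed. Given $Y_{E\setminus e}$, therefore,
$(X_{K_e},Y_e)$ is independent of $X_{V\setminus K_e}$. If
$\bar f=\EE[f|Y_{E\setminus e},X_{V\setminus K_e}]$, it follows that
$\EE[\bar f|Y_E]=f_{E\setminus e}$, and so
$\EE|\nabla_ef_E|\le\EE|f-\bar f|$.

Given $Y_{E\setminus e}$, each configuration of the unpinned spins in $K_e$
has probability at least $C_1^{-|K_e|}$, where $C_1$ does not depend on $p$.
Passing between two such configurations one site at a time, we obtain
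$$
 |f-\bar f|\le C_1^{|K_e|}\sum_{j\in K_e\cap I}
 \EE[\osc_jf\,|\,Y_{E\setminus e},X_{V\setminus K_e}].
$$
Consequently,
$$
 \sum_ew_e\,\EE|\nabla_ef_E|\le\sum_{j\in I}
 \EE\Big[\osc_jf\ \sum_ew_e\,C_1^{|K_e|}\one_{j\in K_e}\Big].
$$
If $j\in K_e$ and $|K_e|=k$, then $w_e\le\ee^{\beta k}w_j$, and there is a tree
with $k$ vertices that contains $j$ and $e$ and whose other $k-2$ edges are
erased. At most $\Delta^{2k}$ trees with $k$ vertices contain $j$. Given $X$,
the inner sum therefore has expectation at most
$w_j\sum_{k\ge2}k(\Delta^2\ee^\beta C_1)^kp^{k-2}$. The series converges for
small $p$, which proves the first bound.

Given $Y_E$, the spins in different components $K$ of the graph of erased
edges are independent; isolated vertices count as components. Averaging over
one component at a time and using Jensen's inequality gives
$$
 \EE|f-f_E|\le\EE\sum_K\big|f-\EE[f|Y_E,X_{V\setminus K}]\big|.
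$$
The same estimates now give the second bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
Let $w$ be $\beta$-regular. Let $S_t\subseteq E$ contain each edge
independently with probability $t$, independently of $(X,Y)$, and set
$$
 U_e(t)=\EE|\nabla_ef_{S_t}|,\qquad U(t)=\sum_ew_eU_e(t).
$$
These are polynomials in $t$. Given distinct $e,e'$, write
$S'=S_t\setminus\{e,e'\}$ and $r_{ee'}=r(e,e'|Y_{S'})$. Differentiating and
using \eqref{eq:two1}, we find
$$
 -U_e'(t)=\sum_{e'\ne e}\EE\big[|\nabla_ef_{S'}|-|\nabla_ef_{S'\cup e'}|\big]
 \le\sum_{e'\ne e}T_{ee'},\qquad
 T_{ee'}:=\EE\big[r_{ee'}|\nabla_{e'}f_{S'}|\big].
$$
We bound $T_{ee'}$ in two ways. As $r_{ee'}\le1$ and $e\notin S_t$ with
probability $1-t$,
\begin{equation}
\label{eq:near}
 T_{ee'}\le\frac{U_{e'}(t)}{1-t}.
\end{equation}
On the other hand, each edge lies in $S_t$ with probability $t$, so
\eqref{eq:two2} gives
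\begin{equation}
\label{eq:far}
 T_{ee'}\le\frac Ct(Q_{ee'}+Q_{e'e}),\qquad
 Q_{ee'}:=\EE\big[\one_{e'\in S_t,\ e'\text{ erased}}\,
 r_{ee'}\,|\nabla_ef_{S_t}|\big].
\end{equation}
Let $\Gamma_\beta(R)$ be defined as in \eqref{eq:gain}, with each term
multiplied by $\ee^{\beta d(e,e')}$. Then
$$
 \sum_{e':\,d(e,e')\ge R}\ee^{\beta d(e,e')}Q_{ee'}\le\Gamma_\beta(R)\,U_e(t).
$$
Use \eqref{eq:near} when $d(e,e')<R$ and \eqref{eq:far} otherwise. Since
$w_e\le\ee^{\beta(d(e,e')+1)}w_{e'}$, we obtain for every integer $R\ge0$
\begin{equation}
\label{eq:ode}
 -U'(t)\le C\bigg\{\frac{\Gamma_\beta(R)}t+
 \one_{R\ge1}\frac{(\Delta\ee^\beta)^R}{1-t}\bigg\}\,U(t).
\end{equation}

To prove \eqref{eq:main}, take $\beta=0$, $w=1$ and $R=0$. At most $2\Delta$
edges meet a given edge, so $\Gamma_0(0)\le K+2\Delta$. Thus \eqref{eq:ode}
gives $U(t)\le t^{-C}U(1)$. For $t\le1/(2M)$ we use \eqref{eq:near} for all
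pairs, which gives $-U'\le2MU$. Together these bounds show that
$U(t)\le n^CU(1)$ for all $t$. Now $\EE|f_{S_t}-1|$ vanishes at $t=0$, and its
derivative is at most $U(t)$. By Lemma \ref{lem:end},
$$
 \|\rho-\tilde\rho\|=\EE|f-1|\le\EE|f-f_E|+\int_0^1U(t)\,dt
 \le n^C\sum_jb_j.
$$

Now let $\beta<\alpha$. Summing over distances gives
$\Gamma_\beta(R)\le C\ee^{-(\alpha-\beta)R}$ for all $R\ge0$. In
\eqref{eq:ode} take $R=0$ for $t\ge\frac12$, and
$R=\lfloor\log(1/t)/(2\log(\Delta\ee^\beta))\rfloor$ for $t<\frac12$. The
quantity in braces is then at most $C(t^{c-1}+t^{-1/2})$, which is integrable
on $(0,1)$. Hence $U(0)\le CU(1)\le C\sum_jw_jb_j$.

Finally, $U_e(0)$ is the distance between the laws of $Y_e$ under $\rho$ and
$\tilde\rho$. Keeping only the revealed values, we see that
$U_e(0)\ge\frac12\|\rho_e-\tilde\rho_e\|$. This controls every vertex that lies
on an edge. For an isolated vertex, $\|\rho_i-\tilde\rho_i\|\le b_i$ by
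convexity. We have proved \eqref{eq:marg}.
\end{proof}

\subsection{Amplifiers}

We now show that the gain is bounded under the hypotheses of our theorems. The
first step turns the gain into the sensitivity of one marginal to the messages
at the ports.

\begin{lem}
\label{lem:amp}
There are constants $c_2,C_2$ with the following property. Fix an instance on
a graph in $\cG$ with $M<\infty$ edges, a pair $(m,v)$, and $R\ge1$ with
$\Gamma(R)>0$. Then there is an instance on a graph in $\cG$ with at most
$C_2M$ vertices, which has a free root $o$ of degree one, some vertices of
degree two designated as ports, and a set $P$ of ports at distance at least
$R$ from $o$, such that the following holds. Let $\Phi(s)$ be the marginal at
$o$ when the ports in $P$ receive $m+sv$ and the other ports receive $m$. Then
$$
 \|\Phi(s)-\Phi(0)\|\ge c_2\Gamma(R)\,s-C_2M^2s^2
$$
whenever $s\ge0$ and $m+sv$ is a probability vector. The instance uses only
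$A$, $\lambda$, and weights of the original instance.
\end{lem}

\begin{proof}
Choose $e,S,Y_S$ that attain the maximum in \eqref{eq:gain}, and let $E'$ be
the set of edges in the sum. These edges are disjoint from $e$. For
probability measures with the same support, let
$d_H(\mu,\nu)=\max\log(\mu/\nu)-\min\log(\mu/\nu)$. This is a metric, and it is
unchanged if both measures are multiplied by the same positive function and
renormalized.

For $e'\in E'$, let $J_{e'}$ be the $d_H$-diameter of the set of laws of
$X_{e'}$ given $Y_{S\setminus e'}$ and $X_e=x$, as $x$ ranges over the possible
values. Each of these laws dominates $\ee^{-J_{e'}}$ times any other, so
$$
 r(e,e'|Y_{S\setminus e'})\le1-\ee^{-J_{e'}}\le J_{e'}.
$$
Conditioning also on the erased value $Y_{e'}$ multiplies all these laws by
one positive function. We may therefore compute every $J_{e'}$ in the same
instance, namely the one that describes the law of $X$ given $Y_S$, with its
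probes inserted and all ports receiving $m$.

We split the endpoints of $e$ in this instance, following Weitz \cite{Wei06}.
That is, we delete both endpoints, and reattach each of their other edges to a
new pinned leaf. There are at most $2\Delta$ such leaves. Let $\nu^z$ be the
Gibbs measure when they are pinned to the values $z$. Conditioning on $X_e=x$
corresponds to one particular choice of $z$. The marginals $\nu^z_{e'}$ have a
common support, on which they are at least $c$. Changing one leaf at a time,
we obtain
$$
 J_{e'}\le C\sum_{z\sim z'}\|\nu^z_{e'}-\nu^{z'}_{e'}\|,
$$
where $z\sim z'$ means that $z,z'$ differ at exactly one leaf. The number of
terms is bounded. Thus there are $z,z'$, which differ only at a leaf $o$ where
they take values $a,b$, such that
$$
 \sum_{e'\in E'}\|\nu^z_{e'}-\nu^{z'}_{e'}\|\ge c\,\Gamma(R).
$$
Make $o$ free, with weight $\lambda$, keep the other leaves pinned, and discard
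isolated vertices. The graph belongs to $\cG$ by admissibility, and the ports
on the edges of $E'$ are at distance at least $R$ from $o$.

Let $\psi$ be the logarithm of the ratio of the probabilities of $a$ and $b$ at
$o$, regarded as a function of the messages. For a port $k$ on $e'\in E'$,
$$
 \partial_k\psi=
 \big\langle\nu^z_{e'}-\nu^{z'}_{e'},\,\partial_k\log B^{Y_{e'}}\big\rangle.
$$
By Lemma \ref{lem:probe}(b), the sum of $|\partial_k\psi|$ over these ports is
at least $c\,\Gamma(R)$. Let $P$ consist of those for which $\partial_k\psi$ is
positive, or of those for which it is negative, whichever carries at least half
of this sum. With the messages as in the statement, we then have
$|\psi'(0)|\ge c\,\Gamma(R)$.

Each factor $\log A(m+sv)$ has bounded first and second derivatives in $s$,
and $|P|\le C_0M$. Differentiating the logarithms of the two partition
functions twice therefore gives $|\psi''(s)|\le CM^2$. Finally, all entries of
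$\Phi(s)$ are at least $c$, so
$|\psi(s)-\psi(0)|\le C\|\Phi(s)-\Phi(0)\|$. Taylor's formula completes the
proof.
\end{proof}

The output $\Phi(0)$ of an amplifier need not be the message $m$ for which it
was designed. We do not look for a fixed point. Instead we build a tree from
the leaves up, and choose each amplifier to fit the output of the previous one.
This is why Lemma \ref{lem:probe} was proved for every pair.

\begin{prop}
\label{prop:gain}
Let $\alpha\ge0$. If $\alpha=0$, assume the hypothesis of Theorem
\ref{thm:main}. If $\alpha>0$, assume strong spatial mixing with rate $\alpha$
on each $\cG_L$. Then for every finite instance on a graph in $\cG$ there is a
pair $(m,v)$ such that $\Gamma(R)\le(3/c_2)\,\ee^{-\alpha R}$ for all $R\ge1$.
\end{prop}

\begin{proof}
Suppose that this fails for some instance with $M$ edges. Then for every pair
there is $R\ge1$ with $c_2\Gamma(R)>3\ee^{-\alpha R}$, and necessarily
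$R\le M$. Choose $0<s_0\le1$ with $C_2M^2s_0\le\ee^{-\alpha M}$. For every
pair, Lemma \ref{lem:amp} provides $R\ge1$ and an amplifier with
\begin{equation}
\label{eq:amp}
 \|\Phi(s)-\Phi(0)\|\ge2\ee^{-\alpha R}s
\end{equation}
for all $0\le s\le s_0$ such that $m+sv$ is a probability vector. Put
$L=C_2M$.

A \emph{signal of depth $\ell$} consists of a finite instance $H$ on a graph in
$\cG_L$, a root of degree at most one with marginal $m$, and a probability
vector $m'$. We require that $m'$ is a convex combination of root marginals
obtained by changing the values of pins at distance at least $\ell$ from the
root. The \emph{strength} of the signal is $\|m'-m\|$. It can be lowered to any
smaller value by moving $m'$ towards $m$. A single pinned vertex gives a signal
of depth $0$ and strength $s_0$.

Given a signal of depth $\ell$ and strength $0<s\le s_0$, let $v=(m'-m)/s$, and
take the amplifier for $(m,v)$. Join each port to the root of its own copy of
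$H$ by an edge with matrix $A$. These edges lie on no cycle, so the resulting
graph belongs to $\cG_L$. Its root marginal is $\Phi(0)$. The unnormalized
weights of the spins at the root are linear in each message separately. Hence
$\Phi(s)$ is a convex combination of root marginals obtained by changing, in
the copies attached to $P$, pins at distance at least $\ell$ from their roots.
By \eqref{eq:amp} we obtain a signal of depth $\ell+R$ and strength
$\min\{s_0,2\ee^{-\alpha R}s\}$.

Iterating yields signals on instances $H_k$, with depths $\ell_k\ge k$ and
strengths $s_k$. By convexity, $H_k$ has two pinnings that differ only at
distance at least $\ell_k$ from the root, and whose root marginals are at
distance at least $s_k$.

Let $\alpha>0$. Either $s_k=s_0$ infinitely often, or $s_k\ee^{\alpha\ell_k}$
doubles at every step from some point on. In both cases
$s_k\ee^{\alpha\ell_k}$ is unbounded. This contradicts strong spatial mixing on
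$\cG_L$.

Let $\alpha=0$. Then $s_k=s_0$ for all $k$. The $H_k$ have bounded degree and
use only finitely many weights. By a diagonal argument, there is a subsequence
along which each ball around the root, with its weights and pins, is eventually
constant, and along which the marginals of both measures on each ball converge.
The balls define an instance on a graph in $\cG_L$. As the specification is
local and $\ell_k\to\infty$, both limits are Gibbs measures of this instance.
Their root marginals are at distance at least $s_0$. The instance is therefore
infinite and has two Gibbs measures, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Propositions \ref{prop:gain} and \ref{prop:comp} with $\alpha=0$. The
constants in Proposition \ref{prop:comp} do not depend on the pair $(m,v)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:free}}

It is trivial that 2 implies 1. Assume 1. By Propositions \ref{prop:gain} and
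\ref{prop:comp}, applied with a slightly smaller rate in place of $\alpha$,
the estimate \eqref{eq:marg} holds for every $\beta<\alpha$ and every finite
instance on a graph in $\cG$. We must pass from single sites to general
functions. Define
$$
 W(\mu,\nu)=\min\ \EE\sum_iw_i\one_{X_i\ne X_i'},
$$
where the minimum is over couplings $(X,X')$ of $\mu$ and $\nu$. The following
lemma is a weighted version of the local coupling of Chen, Liu, Mani and
Moitra \cite{CLMM23}.

\begin{lem}
\label{lem:couple}
Assume 1, and let $0\le\beta<\alpha$. For every finite instance on a graph in
$\cG$, every $\beta$-regular $w$, every $i\in I$ and all spins $a,b$,
$$
 W(\rho^{i\to a},\rho^{i\to b})\le Cw_i.
$$
\end{lem}

\begin{proof}
We may assume that the graph is connected. Fix $\beta<\beta'<\alpha$. For
$\tilde\rho=\rho^{i\to a}$ we have $b_i\le2$ and $b_j=0$ for $j\ne i$. Applying
\eqref{eq:marg} with the weights $\ee^{\beta'd(i,j)}$, we obtain
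\begin{equation}
\label{eq:infl}
 \sum_j\ee^{\beta'd(i,j)}\,\|\rho_j^{i\to a}-\rho_j^{i\to b}\|\le C,
\end{equation}
uniformly over pinnings.

Fix the graph, its weights and $w$. Let $C_*<\infty$ be the least constant for
which the lemma holds for all pinnings and all $i,a,b$. To couple
$\rho^{i\to a}$ and $\rho^{i\to b}$, reveal the free vertices at distance $R$
from $i$ in a uniformly random order, couple each one optimally given the
previous ones, and stop at the first disagreement. When $k$ vertices remain,
the next one disagrees with probability at most $C\ee^{-\beta'R}/k$, by
\eqref{eq:infl}. There are at most $\Delta^R$ vertices, so the probability of
a disagreement is at most $CR\,\ee^{-\beta'R}$.

If there is no disagreement, we couple the spins beyond distance $R$
identically, and the cost is at most $\Delta^{R+1}\ee^{\beta R}w_i$. If we stop
at $j$, the two current pinnings differ only at $i$ and $j$. By the triangle
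inequality for $W$, the coupling can then be completed at expected cost at most
$C_*(w_i+w_j)\le2C_*\ee^{\beta R}w_i$. Thus
$$
 C_*\le\Delta^{R+1}\ee^{\beta R}+CR\,\ee^{-(\beta'-\beta)R}\,C_*.
$$
It remains to choose the constant $R$ so that the last coefficient is at most
$\frac12$.
\end{proof}

\begin{proof}[Proof that 1 implies 3]
For $\varepsilon>0$, the function
$w_j=\varepsilon+\max_{i\in I}\{\delta_iF\,\ee^{-\beta d(i,j)}\}$ is
$\beta$-regular, and $\delta_jF\le w_j$. Let $j_1,\ldots,j_N$ be a uniformly
random ordering of $I$, and independently let $\tilde X\sim\tilde\rho$. Let
$\tau_k$ be the restriction of $\tilde X$ to $\{j_1,\ldots,j_k\}$, and denote
conditioning on it by a superscript. Then
$$
 \tilde\rho F-\rho F=\sum_{k=1}^N\EE[\rho^{\tau_k}F-\rho^{\tau_{k-1}}F].
$$
Condition on $\tau=\tau_{k-1}$ and $j_k=j$. By Lemma \ref{lem:couple},
$\rho^{\tau_k}F$ varies by at most $Cw_j$ as a function of the new spin. That
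spin has law $\tilde\rho^\tau_j$, whereas averaging it under $\rho^\tau_j$
gives $\rho^\tau F$. The conditional expectation of the $k$th term is therefore
at most $Cw_j\|\rho^\tau_j-\tilde\rho^\tau_j\|$ in absolute value.

Average over the $N-k+1$ possible values of $j$, and apply \eqref{eq:marg} to
$\rho^\tau$ and $\tilde\rho^\tau$. This gives the bound
$$
 \frac C{N-k+1}\sum_{j\in I\setminus\{j_1,\ldots,j_{k-1}\}}w_jb_j^\tau,
$$
where $b_j^\tau$ is the local error of the conditioned measures. Given the
ordering, $b_j^\tau$ has mean $b_j$. Each $j$ appears in the sum with
probability $(N-k+1)/N$. So the $k$th term is at most $(C/N)\sum_jw_jb_j$ in
absolute value. Sum over $k$ and let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof that 3 implies 2]
Consider two pinnings that differ on a set $T$ at distance at least $\ell$ from
a free vertex $i$. Interpolate between them by giving each vertex of $T$ its
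second value independently with probability $t$. Differentiating in $t$, we see
that it suffices to prove
$$
 \sum_{j\in T}|\rho^{(j)}_i(a)-\rho_i(a)|\le C\ee^{-\beta\ell},
$$
where $\rho$ corresponds to any intermediate pinning, and $\rho^{(j)}$ is
obtained by switching its value at $j$. The density $F_j$ of $\rho^{(j)}$ with
respect to $\rho$ on the free spins is at most $C$, and depends only on the
neighbors of $j$. Moreover,
$$
 \rho^{(j)}_i(a)-\rho_i(a)=\rho_i(a)\,(\rho^{i\to a}F_j-\rho F_j).
$$
The sum is thus at most $|\rho^{i\to a}F-\rho F|$, where $F=\sum_{j\in T}\pm
F_j$ for suitable signs. We have $\delta_kF\le C$ for all $k$, and
$\delta_kF=0$ if $d(i,k)<\ell-1$. Now apply \eqref{eq:free} with
$\tilde\rho=\rho^{i\to a}$.
\end{proof}

\section{Application: sampling and counting}
\label{sec:appl}

\subsection{Glauber dynamics and partition functions}

A step of Glauber dynamics chooses a uniformly random $j\in I$ and resamples
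its spin from $\gamma^j$. The mixing time is the number of steps needed to come
within total variation distance $\frac14$ of $\rho$ from the worst initial
configuration.

\begin{cor}
\label{cor:poly}
Under the assumptions of Theorem \ref{thm:main}, Glauber dynamics has mixing
time at most $n^C$ for every instance on a graph in $\cG$ with $n\ge2$
vertices. If the model is homogeneous, the partition function has a fully
polynomial randomized approximation scheme on $\cG$.
\end{cor}

\begin{proof}
Let $S\subseteq\bbS$ with $0<\rho(S)\le\frac12$, and let
$\tilde\rho=\rho(\,\cdot\,|S)$. Then $\|\rho-\tilde\rho\|\ge1$. Moreover,
$$
 \sum_jb_j=\frac1{\rho(S)}\sum_j\rho\,|\one_S-\gamma^j\one_S|=2|I|\,\phi(S),
$$
where $\phi(S)$ is the probability that one step started from $\tilde\rho$
leaves $S$. By \eqref{eq:main}, $\phi(S)\ge n^{-C}$. The chain is reversible
with nonnegative spectrum, and $\min\rho\ge\ee^{-Cn}$. Cheeger's inequality and
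the usual spectral bound \cite{LP17} give the mixing time.

To approximate $Z$, write the probability of one configuration as a product of
marginals of successively pinned instances. Each factor is at least $c$, and
can be estimated by sampling \cite{JVV86}.
\end{proof}

For the next result we use two known theorems. Both apply on graphs of bounded
degree to homogeneous models with positive weights, and to proper colorings
with $q\ge\Delta+2$. First, if $\sum_j\|\rho^{i\to a}_j-\rho^{i\to b}_j\|$ is
bounded by a constant under all pinnings, then $\rho$ is spectrally
independent, and Glauber dynamics mixes in $O(n\log n)$ steps \cite{CLV21}.
Second, if $W(\rho^{i\to a},\rho^{i\to b})$ with $w=1$ is bounded by a constant
under all pinnings, then $Z$ can be approximated deterministically within a
factor $1\pm\varepsilon$ in time $(n/\varepsilon)^C$ \cite[Theorem 1]{CFGZZ}.
Lemma \ref{lem:couple} supplies both hypotheses.

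\begin{cor}
\label{cor:opt}
Suppose that a homogeneous nondegenerate model satisfies strong spatial mixing,
with some positive rate, on an admissible class $\cG$. Then on graphs in $\cG$
with $n$ vertices and no pins, Glauber dynamics mixes in $O(n\log n)$ steps,
and the partition function has a deterministic fully polynomial approximation
scheme.
\end{cor}

\subsection{Proper colorings}

Proper colorings are the model with $A=\one\one^{\mathsf T}-\Id$ and
$\lambda=\one$. We let $\bbS$ be the set of proper colorings that extend the
pinning, where an edge between two pinned vertices imposes no constraint. A
probe cannot be substituted for an edge in this model, since it would not
enforce the constraint. It can, however, be attached to a vertex, at the cost
of one unit of degree.

\begin{theorem}
\label{thm:color}
Let $q\ge\Delta+2$, and let $\cG$ be an admissible class with degree bound
$\Delta+1$. If proper $q$-colorings satisfy the hypothesis of Theorem
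\ref{thm:main} on $\cG$, then \eqref{eq:main} and Corollary \ref{cor:poly} hold
on the graphs in $\cG$ of maximum degree at most $\Delta$. If they satisfy
condition 1 of Theorem \ref{thm:free} on $\cG$, then \eqref{eq:free} for
$\beta<\alpha$ and Corollary \ref{cor:opt} hold on these graphs.
\end{theorem}

\begin{proof}
Every instance of degree at most $\Delta+1$ has a proper coloring, so all Gibbs
measures that occur are well defined. The proofs of section \ref{sec:proofs}
apply with the following changes.

\emph{Probes.} Omit the letter $\circ$, and subdivide once each edge that joins
a vertex of the path to its third neighbor. Then $h_a=(A^2)_a$ and
$h_\star=A^2m$. The matrix $A^2=(q-2)\one\one^{\mathsf T}+\Id$ is positive and
invertible, and the products $h_ah_b$ determine the unordered pair $a,b$. The
proof of Lemma \ref{lem:probe} goes through with $N=D(A^2v/A^2m)$ and
$g=g_0^2=A^2$. We attach one end of a probe to a vertex and let the other end
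be a free leaf. This multiplies the weight of the vertex by the positive vector
$B^\theta\one$. Multiplying the spanning families of matrices by $\one$ gives
spanning families of vectors. So (a) and (b) hold for vectors $\xi$, with
$B^\theta\one$ in place of $B^\theta$.

\emph{Observations.} We observe free vertices instead of edges, with
$\PP[Y_i=\theta|X]=\eta\,(B^\theta\one)(X_i)$ and $Y_i=X_i$ otherwise. The
conditional law is obtained by pinning the revealed vertices and attaching
probes to the erased ones, so the degree is at most $\Delta+1$. The gain is
bounded for $R\ge2$ instead of $R\ge1$. This changes only constants, since each
vertex has at most $\Delta$ neighbors. Lemma \ref{lem:two} and the
differential inequality are unchanged.

\emph{Clusters.} In Lemma \ref{lem:end}, the clusters consist of erased
vertices, and $\osc_j$ ranges over the available colors. A cluster of size $k$
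has at most $q^k$ colorings, each of probability at least $C_1^{-k}$. As
$q\ge\Delta+2$, any two are joined by a path of single-site recolorings
\cite{Jer95}, of length at most $q^k$. It suffices to replace $C_1$ by $qC_1$.

\emph{Amplifiers.} In Lemma \ref{lem:amp} we split a single vertex into at most
$\Delta$ leaves. At a vertex at distance at least two from it, the set of
colors not used by pinned neighbors does not depend on $z$. Each such color has
probability at least $c$, as one sees by recoloring the neighbors. The neighbor
of the chosen leaf $o$ is free, since otherwise $o$ has no influence. That
neighbor has at least two available colors, so every entry of $\Phi(s)$ is at
least $c$. The rest of this lemma and Proposition \ref{prop:gain} are
unchanged.

\emph{Couplings.} In Lemma \ref{lem:couple} we let $\rho^{i\to a}$ denote the
measure with $i$ pinned to $a$, for an arbitrary color $a$. Deleting the edges
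between $i$ and pinned vertices does not change these measures, and makes every
color available at $i$. Thus \eqref{eq:infl} holds for all $a,b$, and the
remaining arguments apply as written.
\end{proof}

\end{document}
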